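\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,xurl,hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\FF}{\mathsf F}
\newcommand{\PP}{\mathsf P}
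\title{Bestvina--Brady Groups and Measure Equivalence Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We classify generic Bestvina--Brady groups up to measure equivalence
and prove that their finiteness properties are rigid.
For flag complexes satisfying three combinatorial conditions, we show
that the associated groups are measure equivalent only when the
complexes are isomorphic.
We then consider any countable group, with a bound on the orders of
its finite subgroups, that is measure equivalent to one of them.
Such a group is finitely generated, is of type $\FP_n$ exactly when
the complex is $(n-1)$-acyclic, and is finitely presented exactly when
the complex is simply connected.
No integrability of the coupling is assumed.
The proof linearizes the coupling along flats, using the independence
of two commuting directions.
The results apply to almost every finite graph and to suitable
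triangulations of every closed $3$-manifold.
In particular, we obtain torsion-free groups of type $\FP_3$ that are
not measure equivalent to any torsion-free finitely presented group.
\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 37A20; Secondary 20F65, 20F36, 20J05.

\medskip
\noindent\textbf{Keywords.}
Measure equivalence, Bestvina--Brady groups, right-angled Artin groups,
finiteness properties, tight cocycles.

\section*{Introduction}
\label{sec:introduction}

Let $L$ be a finite flag complex with vertex set $V$, and let $A_L$ be
the right-angled Artin group generated by $V$, in which adjacent
vertices commute. The Bestvina--Brady group $B_L$ is the kernel of the
homomorphism $\chi:A_L\to\Z$ that sends every generator to $1$.
Its finiteness properties are governed by the topology of $L$
\cite{BB}. Two countable groups are measure equivalent if they have
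commuting measure-preserving actions on a nonzero measure space, each
with a fundamental domain of finite measure \cite{Gromov}.
This relation usually erases finiteness properties; for instance, it
identifies all countably infinite amenable groups \cite{OW}.
Our purpose is to solve the measure equivalence classification problem
for generic Bestvina--Brady groups, and to show that their finiteness
properties pass to the groups measure equivalent to them.

The closest earlier work is that of Horbez and Huang \cite{HH1}, who
classified right-angled Artin groups with finite outer automorphism
group up to measure equivalence. They also showed that $A_L$ is measure
equivalent to every graph product of countably infinite amenable groups
over $L$, hence to torsion-free groups that are not finitely generated.
They recovered finite generation under an integrability assumption on
the coupling \cite{HH2}. Escalier and Horbez extended the
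classification to graph products \cite{EH}.
These arguments recognize the conjugates of the vertex groups, all of
which meet $B_L$ trivially. We follow the general scheme of Furman and
Kida \cite{Furman,Kida}, with Adams's argument for trees \cite{Adams}
and a version of the parabolic supports of \cite{HH1}, but we recognize
edges instead of vertices. The control of finiteness properties rests
on a different mechanism, which is absent from $A_L$. A triangle of $L$
determines a subgroup $\Z^2$ of $B_L$ with three distinguished
directions, and these force the coupling to be linear up to a tight
error. This is a measurable counterpart of the rigidity of line
patterns in quasi-isometric geometry \cite{MSW}.

As an application, we treat triangulated $3$-manifolds and random
graphs. For homology spheres, the measure equivalence class of $B_L$
detects whether $L$ is simply connected.

We now state the results. For $J\subset V$, write $J^\perp$ for the set
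of vertices outside $J$ that are adjacent to every vertex of $J$, and
put
\[
 \st J=J\cup J^\perp .
\]
A set of vertices is a \emph{join} if it has a partition into two
nonempty sets $J_1,J_2$ with $J_2\subset J_1^\perp$.
We call $L$ \emph{admissible} if it is connected, has an edge, and
satisfies the following conditions.
\begin{enumerate}
\item[(A1)] For every edge $e$, the set $e^\perp$ has at least two
 vertices, is not a join, and satisfies $(e^\perp)^\perp=e$.
\item[(A2)] Every triangle is an intersection of maximal simplices.
 Any two triangles containing a vertex $v$ are connected by a chain of
 triangles containing $v$ in which consecutive terms lie in a common
 $3$-simplex.
\item[(A3)] For every vertex $v$, the full subcomplex on
 $V\setminus\st v$ is connected.
\end{enumerate}

For admissible $L$ and $L'$, we show that every coupling of $B_L$ with
$B_{L'}$ factors through the bijections $A_L\to A_{L'}$ that preserve
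standard flats. This gives the classification
\[
 \boxed{\ B_L\text{ is measure equivalent to }B_{L'}
        \iff L\cong L'.\ }
\]
Moreover, the two groups have the same covolume in every coupling.

Next, let $H$ be a countable group measure equivalent to $B_L$.
Assume that $H$ has \emph{bounded torsion}, meaning that the orders of
its finite subgroups are bounded. We prove that $H$ is finitely
generated and that, for every $n\geq1$,
\[
 \boxed{
 \begin{aligned}
 H\text{ is of type }\FP_n
   &\iff \widetilde H_i(L;\Z)=0\text{ for all }i<n,\\
 H\text{ is finitely presented}
   &\iff \pi_1(L)=1.
 \end{aligned}}
\]
Thus the Bestvina--Brady theorem holds for every group with bounded
torsion in the measure equivalence class. The coupling is arbitrary.
We do not claim that $H$ is commensurable or quasi-isometric to $B_L$,
and we do not treat groups with unbounded torsion.

The proportion of graphs on $n$ vertices with admissible flag complex
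tends to one as $n\to\infty$. Every closed connected $3$-manifold $M$
also has an admissible triangulation $L$, and for this choice the group
$H$ is
\[
 \begin{cases}
  \text{finitely generated but not of type }\FP_2,
     &H_1(M;\Z)\neq0,\\
  \text{of type }\FP_3\text{ but not finitely presented},
     &H_1(M;\Z)=0,\ \pi_1(M)\neq1,\\
  \text{finitely presented and of type }\FP_3,
     &\pi_1(M)=1.
 \end{cases}
\]

There are three sections.
Section~\ref{sec:classification} recovers the standard flats from a
coupling and proves the classification.
Section~\ref{sec:finiteness} linearizes the coupling along these flats
and determines the finiteness properties of $H$.
Section~\ref{sec:examples} verifies admissibility in the two families
of examples.

\section{The edge correspondence and the classification of couplings}
\label{sec:classification}

Let $L$ be admissible, and write $A=A_L$ and $B=B_L$.
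For $J\subset V$, let $A_J$ be the subgroup generated by $J$.
The empty set is counted as a clique. The group $B\cap A_J$ is infinite
if $|J|\geq2$. It is nonamenable if $J$ is not a clique, since it then
contains the kernel of a surjection from a free group of rank two onto
$\Z$.

We use the following standard facts. The centralizer of $v\in V$ is
$A_{\st v}$ \cite{Servatius}, and $A_I\cap A_K=A_{I\cap K}$.
More generally, for $I,K\subset V$ and $g\in A$,
\begin{equation}\label{eq:parabolic}
 A_I\cap gA_Kg^{-1}=hA_Mh^{-1}
 \quad\text{for some }M\subset I\cap K\text{ and }h\in A_I;
\end{equation}
see \cite[Proposition~3.4]{AM}.
The \emph{extension complex} $L^{\ext}$ is the flag complex whose
vertices are the conjugates of the generators, two of them being
adjacent when they commute \cite{KK}. Each of its simplices is
conjugate to a unique simplex of $L$, called its \emph{type}.

For an edge $\ee=geg^{-1}$ of $L^{\ext}$, with $e=\{v,w\}$, put
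\[
 S_{\ee}=B\cap gA_{\st e}g^{-1},\qquad
 Z_{\ee}=g\langle vw^{-1}\rangle g^{-1}.
\]
The group $S_{\ee}$ is the stabilizer of $\ee$ in $B$. It is
nonamenable by (A1), and $Z_{\ee}$ is central in it.
The goal of this section is to show that couplings preserve these
subgroups, and then to pass from edges to flats.

\subsection{The support of a subgroup}
\label{subsec:support}

Let $(\Omega,\mu)$ be a coupling of a countable group $\Lambda$ with
$B$. Thus $\Omega$ is a nonzero $\sigma$-finite standard measure space
with commuting measure-preserving actions of $\Lambda$ and $B$, each
having a fundamental domain of finite measure. The measure of a
fundamental domain is called the covolume. Statements about points of
$\Omega$ are understood almost everywhere.

For $v\in V$, let $\TT_v$ be the Bass--Serre tree of $A$, viewed as an
HNN extension with stable letter $v$. Its vertex set is
$A/A_{V\setminus\{v\}}$ and its edge set is $A/A_{v^\perp}$.
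The action preserves an orientation of the edges. Let $\Tb_v$ be the
union of the vertices and the ends, with the compact metrizable
topology generated by the half-trees.

\begin{definition}[Sections and supports]
Let $S\leq\Lambda$, let $\Omega_0\subset\Omega$ be
$S\times B$-invariant, and let $E$ be a Borel $B$-space.
An \emph{$S$-section} $\Omega_0\to E$ is a measurable map that is
$S$-invariant and $B$-equivariant. By exhaustion, there is a largest
set $\Omega(S,v)$ on which an $S$-section into the vertex set of
$\TT_v$ exists. The \emph{support} of $S$ at $\omega$ is
\[
 \supp_S(\omega)=\{v\in V:\omega\notin\Omega(S,v)\}.
\]
\end{definition}

The support increases with $S$. If $\varphi$ is an $S$-section into a
countable set and $B_\xi$ is the stabilizer of a value $\xi$, then
\begin{equation}\label{eq:fibre}
 \varphi^{-1}(\xi)\text{ is }S\times B_\xi\text{-invariant and has finite }
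 B_\xi\text{-covolume},
\end{equation}
because $\varphi^{-1}(\xi)/B_\xi$ embeds in $\Omega/B$.

\begin{lemma}\label{lem:support}
Let $S\leq\Lambda$.
\begin{enumerate}
\item[(i)] An $S$-section $\Omega_0\to A/A_J$ exists if and only if
 $\supp_S\subset J$ on $\Omega_0$.
\item[(ii)] If $S$ is infinite, then $|\supp_S|\geq2$.
\item[(iii)] If $S$ is normal in $R\leq\Lambda$, then $\supp_S$ is
 $R$-invariant and $\supp_R\subset\st(\supp_S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\notin J$, the set $A/A_J$ maps equivariantly to the vertex set
of $\TT_v$. Conversely, repeated use of \eqref{eq:parabolic} shows that
every point stabilizer in $\prod_{v\notin J}A/A_{V\setminus\{v\}}$ lies
in a conjugate of $A_J$. This product therefore maps equivariantly to
$A/A_J$, which proves (i).

If $\supp_S\subset\{v\}$ on a non-null set, we obtain a section into
$A/\langle v\rangle$, on which $B$ acts freely. By \eqref{eq:fibre},
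some $S$-invariant set has finite positive measure. Since $S$ has a
fundamental domain in $\Omega$, it is finite. This proves (ii).

For (iii), translation by an element of $R$ takes $S$-sections to
$S$-sections, so $\supp_S$ is $R$-invariant. Work on the set where
$\supp_S=J$, and let $u\notin\st J$. There is an $S$-section into the
vertex set of $\TT_u$. If two such sections differed on a non-null set,
the first edge of the geodesic between them would be an $S$-section
into $A/A_{u^\perp}$. By (i) we would have $J\subset u^\perp$, contrary
to $u\notin\st J$. The section is thus unique, and hence $R$-invariant.
\end{proof}

The group $A_{\st v}$ fixes both ends of the axis of $v$ in $\TT_v$.
Consequently,
\begin{equation}\label{eq:end}
 \supp_S\subset\st v\text{ on }\Omega_0
 \quad\Longrightarrow\quad
 \text{there is an $S$-section }\Omega_0\to\Tb_v .
\end{equation}
The next criterion is a form of the boundary amenability of trees; compare
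\cite[\S5.2]{BO}.

\begin{lemma}\label{lem:amenable}
Suppose that, on a non-null set $\Omega_0$, there is an $S$-section
$\nu_v:\Omega_0\to\Prob(\Tb_v)$ for every $v\in V$. Then $S$ is
amenable. In particular, $S$ is amenable if $\supp_S$ is a clique on a
non-null set, and a subgroup of $B$ is amenable if it fixes a
probability measure on every $\Tb_v$.
\end{lemma}

\begin{proof}
Choose a base vertex in each tree. For a vertex $\xi$, put
$m_n(\xi)=\delta_\xi$. For an end $\xi$, let $m_n(\xi)$ be the uniform
measure on the first $n$ vertices of the ray from the base vertex to
$\xi$. Then $\|g\,m_n(\xi)-m_n(g\xi)\|_1\to0$ for all $g\in A$ and all
$\xi$.

Let $D$ be the product of the vertex sets of the trees $\TT_v$. The
action of $A$ on $D$ is free by \eqref{eq:parabolic}. For $x$ in a
$B$-fundamental domain of $\Omega_0$, define
\[
 M_n(x)=\bigotimes_{v\in V}\int m_n\,d\nu_v(x)\in\Prob(D),
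\]
and extend $M_n$ to $\Omega_0$ by $B$-equivariance. Since the $\nu_v$
are sections, $\|M_n(s\omega)-M_n(\omega)\|_1\to0$ pointwise for each
$s\in S$. By dominated convergence, the $M_n$ define asymptotically
$S$-invariant nonnegative functions of constant positive integral on
$(\Omega_0\times D)/B$. As an $S$-space, this is a disjoint union of
copies of $\Omega_0$, so it has an $S$-fundamental domain. Integration
over the translates of that domain gives asymptotically invariant
probability measures on $S$. Hence $S$ is amenable.

The assertion about cliques follows from \eqref{eq:end}. The last
assertion is the case $\Lambda=B=\Omega$, with the left and right
translation actions.
\end{proof}

We combine this criterion with the argument of Adams \cite{Adams}.

\begin{lemma}\label{lem:cyclic}
Let $Z$ be an infinite cyclic normal subgroup of $R\leq\Lambda$.
\begin{enumerate}
\item[(i)] On the set where $v\in\supp_Z$, there is an $R$-section into
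 $\Prob(\Tb_v)$.
\item[(ii)] If $R$ is nonamenable, then $(\supp_Z)^\perp$ is not a
 clique.
\end{enumerate}
\end{lemma}

\begin{proof}
Work on the set where $v\in\supp_Z$. The $B$-equivariant maps into
$\Prob(\Tb_v)$ form a weak-$*$ compact convex set, in which $Z$ has a
fixed point. This is a $Z$-section $\nu$.

A nonzero finite measure on the vertices of $\TT_v$ canonically
determines a vertex: take the circumcentre of its finitely many largest
atoms, and take the initial vertex if this is the midpoint of an edge.
Therefore no $Z$-section into $\Prob(\Tb_v)$ charges the vertices on a
non-null set. Nor can its third tensor power charge the triples of
distinct ends, since such a triple has a median vertex. It follows that
every $Z$-section is carried by at most two ends.

Enumerate $R=\{r_1,r_2,\ldots\}$ and apply this conclusion to
$\sum_j2^{-j}\,\nu\circ r_j$. Its set of atoms is the union of those of
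all the $\nu\circ r_j$, and so is $R$-invariant. The uniform measure on
this set is the section required in (i).

Suppose that $\supp_Z=J$ on a non-null set, with $J^\perp$ a clique.
By Lemma~\ref{lem:support}(iii), we have $\supp_R\subset\st J$ there.
We obtain an $R$-section into $\Prob(\Tb_v)$ from (i) when $v\in J$,
from \eqref{eq:end} when $v\in J^\perp$, and from the definition of the
support when $v\notin\st J$. Lemma~\ref{lem:amenable} then shows that
$R$ is amenable.
\end{proof}

\subsection{The correspondence between edges}
\label{subsec:edges}

Call $K\subset V$ a \emph{wide join} if it is a join of two sets that
each have at least two vertices, and put
\[
 \mathcal W=\bigsqcup_{K\text{ a wide join}}A/A_K .
\]
By (A1), each $\st e$ is a wide join, and $e$ is the set of its vertices
that are adjacent to all the others. We may therefore regard the set
$\mathcal E$ of edges of $L^{\ext}$ as a subset of $\mathcal W$, by
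identifying $geg^{-1}$ with $gA_{\st e}$.

Let $L'$ be a second admissible complex. We use primes for the objects
associated with it.

\begin{proposition}\label{prop:edges}
Let $\Omega$ be a coupling of $B$ and $B'$. There is a measurable family
of bijections $\theta_\omega:\mathcal E\to\mathcal E'$ such that
\[
 \theta_{bb'\omega}=b'\theta_\omega b^{-1}
 \qquad(b\in B,\ b'\in B').
\]
Two edges lie in a common simplex if and only if their images under
$\theta_\omega$ do.
\end{proposition}

The proof uses two lemmas. The first produces sections into
$\mathcal W$, and the second identifies their values.

\begin{lemma}\label{lem:product}
Let $\Omega$ be a coupling of $\Lambda$ with $B$, and let $N$ be a
nonamenable normal subgroup of $R\leq\Lambda$. If $N$ is centralized by
an element of infinite order of $\Lambda$, then there is an $R$-section
$\Omega\to\mathcal W$.
\end{lemma}

\begin{proof}
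Let $Z$ be generated by such an element, and put $P=\supp_Z(\omega)$
and $Q=\supp_N(\omega)$. Apply Lemmas~\ref{lem:support}
and~\ref{lem:cyclic} to the central subgroup $Z$ of $ZN$. They give
\[
 |P|\geq2,\qquad |P^\perp|\geq2,\qquad Q\subset P\cup P^\perp .
\]
By Lemma~\ref{lem:amenable}, the set $Q$ is not a clique. The complement
of the graph induced on $Q$ thus has a component $I$ with $|I|\geq2$.
Choose $I$ as a function of $Q$, so that it is $R\times B$-invariant.
Since $I$ is not a join, it lies in $P$ or in $P^\perp$. Hence
$|I^\perp|\geq2$, and $\st I$ is a wide join. Finally,
$\supp_R\subset\st Q\subset\st I$, and Lemma~\ref{lem:support}(i)
provides the section.
\end{proof}

\begin{lemma}\label{lem:orbit}
For $\ee\in\mathcal E$, the only point of $\mathcal W$ with a finite
$S_{\ee}$-orbit is $\ee$.
\end{lemma}

\begin{proof}
After conjugation, $\ee=e=\{v,w\}$ is an edge of $L$. Let $gA_K$ have a
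finite orbit. For some $n\geq1$, all the elements $(xv^{-1})^n$ with
$x\in\st e$ lie in $gA_Kg^{-1}$. Write
$A_{\st e}\cap gA_Kg^{-1}=hA_Mh^{-1}$ as in \eqref{eq:parabolic}.
Exponent sums show that $M=\st e$. Thus
\[
 \st e\subset K,\qquad A_{\st e}\subset gA_Kg^{-1}.
\]
Write $K$ as a join of $K_1$ and $K_2$ with $|K_i|\geq2$. Since
$e^\perp$ is not a join, we may assume that $e^\perp\subset K_2$. Then
$K_1\subset(e^\perp)^\perp=e$, so $K_1=e$ and $K=\st e$.

It follows that $gvg^{-1}$ and $gwg^{-1}$ centralize $A_{\st e}$. By
(A1), this centralizer is $\bigcap_{x\in\st e}A_{\st x}=A_e$.
Exponent sums now give $gvg^{-1}=v$ and $gwg^{-1}=w$, so
$g\in A_{\st e}$.
\end{proof}

We shall use Lemma~\ref{lem:orbit} as follows. Let $R'\leq B'$, let
$\Omega_1$ be an $S_{\ee}\times R'$-invariant set of finite
$R'$-covolume, and let $\psi:\Omega\to\mathcal W$ be an $R'$-section.
Then $\psi$ pushes the measure on $\Omega_1/R'$ to a finite
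$S_{\ee}$-invariant measure on $\mathcal W$. Such a measure is carried
by finite orbits, so
\begin{equation}\label{eq:return}
 \psi=\ee\quad\text{on }\Omega_1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:edges}]
Fix $\ee\in\mathcal E$, and take the supports of subgroups of $B$ in
$V'$. We first show that $J=\supp_{Z_{\ee}}$ is a clique.
By Lemmas~\ref{lem:support} and~\ref{lem:cyclic}, we have $|J|\geq2$,
the set $J^\perp$ is not a clique, and there is an $S_{\ee}$-section
$\varphi$ with values in $A'/A'_{\st J}$. Let $\Omega_1$ be a non-null
level set of $(J,\varphi)$, on which $\varphi=aA'_{\st J}$. Put
\[
 R'=B'\cap aA'_{\st J}a^{-1},\qquad
 N_0=B'\cap aA'_Ja^{-1},\qquad
 N=B'\cap aA'_{J^\perp}a^{-1}.
\]
By \eqref{eq:fibre}, the set $\Omega_1$ has finite $R'$-covolume.
The group $N$ is nonamenable and normal in $R'$, and it commutes with
the infinite torsion-free group $N_0$. Lemma~\ref{lem:product} gives an
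$R'$-section $\psi:\Omega\to\mathcal W$, and \eqref{eq:return} shows
that $\Omega_1\subset\psi^{-1}(\ee)$. Hence $\Omega_1$ also has finite
$S_{\ee}$-covolume.

For $v\in J$, Lemma~\ref{lem:cyclic}(i) provides an $S_{\ee}$-section
into $\Prob(\Tb{}'_v)$. Its average over $\Omega_1/S_{\ee}$ is a
probability measure fixed by $R'$, and therefore by $N_0$. For
$v\notin J$, the group $N_0$ fixes a vertex of $\TT'_v$. By
Lemma~\ref{lem:amenable}, it is amenable. Thus $J$ is a clique.

Choose an edge $e'\subset J$, as a function of $J$. Since
$\st J\subset\st e'$, we obtain an $S_{\ee}$-section
$\varphi_{\ee}:\Omega\to\mathcal E'$ with values of type $e'$.
By symmetry, there are $S'_{\ee'}$-sections
$\varphi'_{\ee'}:\Omega\to\mathcal E$. Applying \eqref{eq:return} to
the level sets of these maps, in both directions, gives
\[
 \varphi_{\ee}(\omega)=\ee'\iff\varphi'_{\ee'}(\omega)=\ee .
\]
This holds for every choice of the sections, so each of them is unique.
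Hence $\theta_\omega(\ee)=\varphi_{\ee}(\omega)$ defines a family of
bijections with the stated equivariance. Uniqueness also shows that
there was only one choice of $e'$:
\begin{equation}\label{eq:type}
 \supp_{Z_{\ee}}(\omega)\text{ is the type of }\theta_\omega(\ee).
\end{equation}

Suppose now that $\ee$ and $\ff$ lie in a common simplex. Then
$Z_{\ff}\leq S_{\ee}\cap S_{\ff}$, so $(\varphi_{\ee},\varphi_{\ff})$
is a $Z_{\ff}$-section. Let $(\ee',\ff')$ be a value taken on a non-null
set, and let $C$ be its stabilizer in $A'$. After conjugation we may
assume that $\ff'=f'$ is an edge of $L'$. By \eqref{eq:parabolic},
$C=hA'_Mh^{-1}$ with $h\in A'_{\st f'}$.
Lemma~\ref{lem:support}(i) and \eqref{eq:type} give $f'\subset M$.
Since $h$ centralizes $f'$, both vertices of $f'$ belong to $C$, and so
commute with both vertices of $\ee'$. Thus $\ee'$ and $\ff'$ lie in a
common simplex. The converse follows by symmetry.
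\end{proof}

\subsection{Standard flats and the classification}
\label{subsec:flats}

A \emph{standard flat} of rank $k$ is a coset $gA_\sigma$, where
$\sigma$ is a clique with $k$ vertices. Those of rank zero are the
points of $A$, and those of rank one are called \emph{lines}.
A bijection $f:A\to A'$ is \emph{flat-preserving} if $f$ and $f^{-1}$
send standard flats to standard flats. Such a bijection preserves rank,
and on each flat it is a product of bijections of the factors, up to a
permutation of these factors. It induces an isomorphism
$L^{\ext}\to L'^{\,\ext}$, which sends $gvg^{-1}$ to $g'v'g'^{-1}$
when $f(g\langle v\rangle)=g'\langle v'\rangle$.

\begin{theorem}\label{thm:classification}
Let $L,L'$ be admissible, and let $\Omega$ be a coupling of $B$ and
$B'$. There is a measurable family of flat-preserving bijections
$f_\omega:A\to A'$ such that
\begin{equation}\label{eq:equivariant}
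 f_{bb'\omega}=b'f_\omega b^{-1}\qquad(b\in B,\ b'\in B').
\end{equation}
Moreover, $L\cong L'$, and $B$ and $B'$ have the same covolume in
$\Omega$.
\end{theorem}

We first recover the vertices from the edges, by an argument in the
manner of Whitney \cite{Whitney}.

\begin{lemma}\label{lem:whitney}
Let $\theta:\mathcal E\to\mathcal E'$ be a bijection under which two
edges lie in a common simplex if and only if their images do. Then
$\theta$ is induced by a unique isomorphism
$L^{\ext}\to L'^{\,\ext}$.
\end{lemma}

\begin{proof}
The maximal families of edges that pairwise lie in a common simplex are
the edge sets of the maximal simplices. Maximal simplices of $L$ remain
maximal in $L^{\ext}$. By (A2), the edge sets of triangles are therefore
exactly the three-element intersections of these families. Hence
$\theta$ and $\theta^{-1}$ preserve triangles.

For a triangle $t$ and a vertex $\mathsf v\in t$, let
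$\theta_t(\mathsf v)$ be the common vertex of the images of the two
edges of $t$ at $\mathsf v$. Consider the three edges at $\mathsf v$ in
a $3$-simplex. Their images meet pairwise and do not form a triangle, so
they have a common vertex. Thus
$\theta_t(\mathsf v)=\theta_{t'}(\mathsf v)$ whenever $t$ and $t'$ lie
in a common $3$-simplex.

The triangles of $L^{\ext}$ containing $v\in V$ are the
$A_{\st v}$-conjugates of the triangles of $L$ containing $v$. By (A1),
each generator $x\in\st v$ lies in one of the latter triangles, which
it then centralizes. The chain condition in (A2) consequently passes to
$L^{\ext}$, and $\theta_t(\mathsf v)$ is independent of $t$. Since every
edge lies in a triangle, the resulting vertex map induces $\theta$. The
same construction applied to $\theta^{-1}$ gives its inverse.
Uniqueness holds because every vertex is the intersection of two edges.
\end{proof}

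\begin{proof}[Proof of Theorem~\ref{thm:classification}]
We check that $\operatorname{Out}(A)$ is finite. By
\cite{Laurence,Servatius}, in the presence of (A3) it suffices to
exclude distinct vertices $v,w$ with $v^\perp\subset\st w$. Given such
vertices, choose an edge $e$ containing $v$ but not $w$. Then
$e^\perp\subset\st w$. If $w\in e^\perp$, then $e^\perp$ is a join, and
otherwise $w\in(e^\perp)^\perp$. Both possibilities contradict (A1).

Huang proved that, when $\operatorname{Out}(A)$ and
$\operatorname{Out}(A')$ are finite, every isomorphism
$L^{\ext}\to L'^{\,\ext}$ is induced by a unique flat-preserving
bijection $A\to A'$ \cite[Section~4]{Huang}. Together with
Proposition~\ref{prop:edges} and Lemma~\ref{lem:whitney}, this defines
$f_\omega$ and gives \eqref{eq:equivariant}. The family is measurable,
since $f_\omega(g)=g'$ exactly when the isomorphism sends $gLg^{-1}$ to
$g'L'g'^{-1}$. The flats of positive rank through a point form the face
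poset of $L$, so $L\cong L'$.

Finally, $B$ acts freely on the lines, with the lines
$\langle v\rangle$, $v\in V$, as orbit representatives. Put
\[
 \Omega_{v,v'}=\{\omega:f_\omega(\langle v\rangle)=\langle v'\rangle\}.
\]
For fixed $v$, these sets partition a $B'$-fundamental domain. For fixed
$v'$, they partition a $B$-fundamental domain. Summing their measures in
both orders and using $|V|=|V'|$ shows that the covolumes agree.
\end{proof}

In Section~\ref{sec:finiteness}, we apply this theorem to the
self-couplings of $B$ that arise from an arbitrary measure equivalent
group.

\section{Linearization along flats and finiteness properties}
\label{sec:finiteness}

We keep $L$, $A$ and $B$ as above, and let $\mathcal G$ be the group of
flat-preserving bijections of $A$, with the topology of pointwise
convergence. It contains $B$ as a group of left translations.
Fix a coupling $(\Omega,\mu)$ of a countable group $H$ with $B$,
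normalized so that $X=\Omega/B$ is a probability space.
A family of real random variables $(U_j)$ is \emph{tight} if
$\sup_j\mathbb P(|U_j|>t)\to0$ as $t\to\infty$.

\begin{theorem}\label{thm:finiteness}
Let $L$ be admissible, and let $H$ be a countable group with bounded
torsion that is measure equivalent to $B_L$. Then $H$ is finitely
generated. It is of type $\FP_n$ if and only if
$\widetilde H_i(L;\Z)=0$ for all $i<n$, and it is finitely presented if
and only if $L$ is simply connected.
\end{theorem}

Section~\ref{subsec:action} constructs an action of $H$ on the standard
flats and counts its orbits. Section~\ref{subsec:linear} shows that the
stabilizers are finitely generated and virtually abelian, and
Section~\ref{subsec:brown} deduces the theorem.

\subsection{The action of a measure equivalent group}
\label{subsec:action}

The following proposition uses the self-coupling argument of Furman
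\cite{Furman}; see also \cite{Kida,BFS}. We include the short proof.

\begin{proposition}\label{prop:action}
There are a homomorphism $\pi:H\to\mathcal G$ and a measurable map
$\Phi:\Omega\to\mathcal G$ such that
\begin{equation}\label{eq:Phi}
 \Phi(b\eta\omega)=b\,\Phi(\omega)\,\pi(\eta)^{-1}
 \qquad(b\in B,\ \eta\in H).
\end{equation}
\end{proposition}

\begin{proof}
The space $\Sigma=(\Omega\times\Omega)/H$ is a self-coupling of $B$.
Theorem~\ref{thm:classification} gives an $H$-invariant map
$F:\Omega\times\Omega\to\mathcal G$ with
$F(b\omega,b'\omega')=bF(\omega,\omega')b'^{-1}$. Put
\[
 \gamma(\omega_1,\omega_2,\omega_3)
 =F(\omega_1,\omega_3)^{-1}F(\omega_1,\omega_2)F(\omega_2,\omega_3).
\]
This map descends to the finite measure space
$(X\times X\times\Omega)/H$, and the action of $B$ on the third
coordinate conjugates its values. For each edge $\ee$, the law of
$\gamma(\ee)$ is therefore $S_{\ee}$-invariant. By
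Lemma~\ref{lem:orbit}, $\gamma$ fixes every edge, so $\gamma=1$.

By Fubini's theorem, we may choose $\omega_0$ such that
$\Phi(\omega)=F(\omega,\omega_0)$ is $B$-equivariant and
\begin{equation}\label{eq:F}
 F(\omega,\omega')=\Phi(\omega)\Phi(\omega')^{-1}.
\end{equation}
Since $F$ is $H$-invariant, $\Phi(\eta\omega)^{-1}\Phi(\omega)$ is
almost everywhere equal to a constant $\pi(\eta)$. This gives
\eqref{eq:Phi}, from which it follows that $\pi$ is a homomorphism.
\end{proof}

We let $H$ act on $A$ through $\pi$, and write $H_{\FF}$ for the
stabilizer of a standard flat $\FF$.

\begin{lemma}\label{lem:count}
Every $H_{\FF}$ is amenable, and it is finite when $\FF$ has rank at
most one. The group $H$ has infinitely many orbits of points. If $H$ has
bounded torsion, it has finitely many orbits of chains of flats of
positive rank.
\end{lemma}

\begin{proof}
The map $\omega\mapsto\Phi(\omega)\FF$ is an $H_{\FF}$-section into the
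set of flats of the same rank. Hence $\supp_{H_{\FF}}$ is a clique of
size at most that rank. The first assertion follows from
Lemmas~\ref{lem:amenable} and~\ref{lem:support}(ii).

Let $\Xi$ be either the set of points or the set of lines, so that $B$
acts freely on $\Xi$. For $\xi,\xi'\in\Xi$, put
$a(\xi,\xi')=\mu\{\omega:\Phi(\omega)\xi=\xi'\}$. Summing over orbit
representatives gives
\[
 \sum_{\xi'\in B\backslash\Xi}a(\xi,\xi')=\mu(\Omega/B)=1,\qquad
 \sum_{\xi\in H\backslash\Xi}\frac{a(\xi,\xi')}{|H_\xi|}=\mu(\Omega/H).
\]
Consequently,
\begin{equation}\label{eq:count}
 \sum_{\xi\in H\backslash\Xi}\frac1{|H_\xi|}
 =|B\backslash\Xi|\;\mu(\Omega/H).
\end{equation}
For points, $B\backslash\Xi\cong\Z$, so there are infinitely many
$H$-orbits. For lines, $|B\backslash\Xi|=|V|$, so bounded torsion gives
finitely many $H$-orbits. Every flat of positive rank contains a line,
and every line lies in finitely many flats. The last assertion follows.
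\end{proof}

\subsection{Linearization in three commuting directions}
\label{subsec:linear}

Amenability alone does not make $H_{\FF}$ finitely generated. To obtain
finite generation, we use the fact that the self-coupling $\Sigma$ is a
coupling of the kernel of $\chi$.

A \emph{flag} is a pair $(\PP,\lambda)$ consisting of a flat of rank two
and a line in it. For parallel lines $\lambda,\lambda'\subset\PP$, put
\[
 [\lambda,\lambda']=\chi(a')-\chi(a),
\]
where $a\in\lambda$ and $a'\in\lambda'$ lie on a common transverse
line. This integer does not depend on the transverse line and is
invariant under left translations.

\begin{lemma}\label{lem:linear}
There are real measurable functions $\alpha(\sigma;\PP,\lambda)$ and
$\psi(\sigma;\PP,\lambda)$ of $\sigma\in\Sigma$, indexed by the flags,
with the following properties. Both are invariant under
$(\sigma,\PP,\lambda)\mapsto((b,b')\sigma,b'\PP,b'\lambda)$ for
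$b,b'\in B$. For parallel lines $\lambda,\lambda'\subset\PP$, we have
$\alpha(\sigma;\PP,\lambda)=\alpha(\sigma;\PP,\lambda')$ and
\begin{equation}\label{eq:linear}
 [F(\sigma)\lambda,F(\sigma)\lambda']
 =\alpha(\sigma;\PP,\lambda)\,[\lambda,\lambda']
  +\psi(\sigma;\PP,\lambda')-\psi(\sigma;\PP,\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the quotient of $\Sigma$ by the first copy of $B$, with its
measure normalized to be a probability measure. The function
$h_y=\chi\circ F(\sigma)$ on $A$ depends only on the image $y$ of
$\sigma$. The second copy of $B$ acts on $Y$, and
$h_{by}(ba)=h_y(a)$.

Fix an ordered edge $(u,v)$ and complete it to a triangle $\{u,v,w\}$,
using (A1). Since $F(\sigma)$ is a product map on $A_{\{u,v,w\}}$, the
value $h_y(u^iv^jw^k)$ is a sum of three functions of $i$, $j$ and $k$
separately. Put
\[
 U_n(y)=h_y(u^n)-h_y(1),\qquad W_n(y)=h_y(v^n)-h_y(1),
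 \qquad Ty=(uv^{-1})^{-1}y.
\]
Then $U_n$ is invariant under $vw^{-1}$, and $W_n$ is invariant under
$uw^{-1}$. Moreover,
\begin{equation}\label{eq:web}
 U_{n+m}=U_n+U_m\circ T^n,\qquad
 U_n(y)+W_{-n}(y)=h_{T^ny}(1)-h_y(1).
\end{equation}
In particular, the family $(U_n+W_{-n})_{n\in\Z}$ is tight.

Suppose first that $\langle uw^{-1},vw^{-1}\rangle\cong\Z^2$ acts
ergodically on $Y$. If a bounded function is invariant under one
generator, its ergodic averages under the other converge to a function
invariant under both, which is constant. The invariant
$\sigma$-algebras of the two generators are thus independent. Hence
$U_n$ and $W_{-n}$ are independent.

If $\mathbb P(|U_n+W_{-n}|>t)\leq\delta<\frac12$, independence gives a
constant $c$ with $\mathbb P(|U_n+c|>t)\leq\delta$. The least median
$a_n$ of $U_n$ then satisfies $|a_n+c|\leq t$. It follows that
$(U_n-a_n)$ is tight. The first identity in \eqref{eq:web} now shows
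that $a_{n+m}-a_n-a_m$ is bounded. Therefore $a_n=\alpha n+O(1)$ for
some $\alpha\in\R$, and $(U_n-\alpha n)$ is tight.

In general, apply this argument to the ergodic components of the
$\Z^2$-action. The slope $\alpha$ is the limit of the conditional
medians divided by $n$, so it is measurable and $T$-invariant. By
dominated convergence, $(U_n-\alpha n)$ is tight on $Y$.

A tight real cocycle is a coboundary \cite{MS}; we recall the argument.
Consider the skew product
$(y,t)\mapsto(Ty,t+U_1(y)-\alpha(y))$ on $Y\times\R$. Take a weak-$*$
limit point, against $L^1(Y;C_0(\R))$, of the averages of the iterates
of $\mathbb P\otimes\delta_0$. By tightness, it is an invariant
probability measure with first marginal $\mathbb P$. The least median
$\psi(y)$ of its fibre over $y$ satisfies
\begin{equation}\label{eq:coboundary}
 U_n=\alpha n+\psi\circ T^n-\psi .
\end{equation}

Every flag has the form $(bA_{\{u,v\}},b\langle v\rangle)$ for a unique
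ordered edge $(u,v)$ and a unique $b\in B$. Assign to it the functions
$\alpha(b^{-1}y)$ and $\psi(b^{-1}y)$ constructed for that edge. The
lines parallel to $b\langle v\rangle$ in this flat are
$b(uv^{-1})^n\langle v\rangle$, $n\in\Z$, so \eqref{eq:coboundary} is
the identity \eqref{eq:linear}.
\end{proof}

We transfer this linearization from $B$ to $H$ by comparing two
independent points of $X$.

\begin{proposition}\label{prop:stabilizers}
Suppose that $H$ has bounded torsion. For every standard flat $\FF$, a
finite-index subgroup of $H_{\FF}$ has a homomorphism with finite kernel
onto a finitely generated free abelian group. In particular, $H_{\FF}$
is of type $\mathrm F_\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:count}, we may assume that
$\FF=\ell_1\times\cdots\times\ell_k$ with $k\geq2$. Let $H^0$ be the
finite-index subgroup of $H_{\FF}$ preserving each coordinate
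direction. It acts on each factor $\ell_i$.

Fix $i$ and a base point $o\in\ell_i$. For $p,p'\in\ell_i$, let
$\Delta_x(p,p')$ be the increment of $\chi\circ\Phi(\omega)$ when the
$i$-th coordinate changes from $p$ to $p'$. It depends only on the image
$x\in X$ of $\omega$, and not on the other coordinates. The map
$p\mapsto\Delta_x(o,p)$ is a bijection $\ell_i\to\Z$, and
\begin{equation}\label{eq:Delta}
 \Delta_{\eta x}(\eta p,\eta p')=\Delta_x(p,p')\qquad(\eta\in H^0).
\end{equation}

Choose a flat $\PP\subset\FF$ of rank two containing the $i$-th
direction. The points $p\in\ell_i$ index a family of parallel lines
$\lambda_p\subset\PP$. For any flag $(\PP_1,\lambda)$, the function
\[
 (\omega,\omega')\longmapsto
 \psi\bigl([\omega,\omega'];\Phi(\omega')\PP_1,\Phi(\omega')\lambda\bigr)
\]
descends to $X\times X$, where $[\omega,\omega']$ denotes the class in
$\Sigma$. Its law depends only on the $H$-orbit of the flag, and there
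are finitely many such orbits by Lemma~\ref{lem:count}. Apply
\eqref{eq:linear} to the lines $\Phi(\omega')\lambda_o$ and
$\Phi(\omega')\lambda_p$, using \eqref{eq:F}. We obtain a measurable
function $\alpha$ on $X\times X$ such that the family
\begin{equation}\label{eq:two-copies}
 \Delta_x(o,p)-\alpha(x,x')\,\Delta_{x'}(o,p),\qquad p\in\ell_i,
\end{equation}
is tight.

As $p$ leaves finite sets, $|\Delta_x(o,p)|\to\infty$ for every $x$.
Thus
\[
 \frac{\Delta_x(o,p)}{\Delta_{x'}(o,p)}\longrightarrow\alpha(x,x')
 \quad\text{in measure},
\]
and the limit does not change if $o$ is replaced by another point. It
follows that $\alpha(x,x')\alpha(x',x)=1$ and
$\alpha(x,x')\alpha(x',x'')=\alpha(x,x'')$. By Fubini's theorem,
$\alpha(x,x')=s(x)/s(x')$ for a measurable $s:X\to\R^\times$.
By \eqref{eq:Delta}, the function $\alpha$ is invariant under the
diagonal action of $H^0$. Hence $s(\eta x)=\varepsilon(\eta)s(x)$ for a
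homomorphism $\varepsilon:H^0\to\R^\times$. The law of $\log|s|$ is
invariant under translation by $\log|\varepsilon(\eta)|$, so
$\varepsilon$ takes values in $\{\pm1\}$. We replace $H^0$ by the
intersection of the kernels of these $k$ sign characters.

Put $D_p(x)=\Delta_x(o,p)/s(x)$, and let $m_i(p)$ be a median of $D_p$.
By \eqref{eq:two-copies}, the family $D_p(x)-D_p(x')$ is tight.
Since $x$ and $x'$ are independent, the family $D_p-m_i(p)$ is tight as
well. In particular, $|m_i(p)|\to\infty$ as $p$ leaves finite sets.
For $\eta\in H^0$, equation \eqref{eq:Delta} gives
$D_{\eta p}(\eta x)-D_{\eta o}(\eta x)=D_p(x)$, and tightness yields
\begin{equation}\label{eq:quasi}
 \sup_{\eta\in H^0,\ p\in\ell_i}
 |m_i(\eta p)-m_i(\eta o)-m_i(p)|<\infty .
\end{equation}

Write $o_i$ for the base point chosen in $\ell_i$, and define
\[
 q:H^0\to\R^k,\qquad
 q(\eta)=\bigl(m_1(\eta o_1),\ldots,m_k(\eta o_k)\bigr).
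\]
By \eqref{eq:quasi}, each coordinate of $q$ is a quasimorphism.
Bounded sets have finite preimages under $q$, because the $m_i$ are
proper and the stabilizers of points of $A$ are finite. Since $H^0$ is
amenable, $q$ lies within bounded distance of a homomorphism. This
homomorphism has finite kernel and discrete image in $\R^k$, which
proves the proposition.
\end{proof}

\subsection{The filtration of the building}
\label{subsec:brown}

Let $\mathbb B$ be the geometric realization of the poset of standard
flats. It is the Davis realization of the right-angled building of $A$.
It has a $\mathrm{CAT}(0)$ cubical structure, and in particular it is
contractible \cite{Davis}. Let $\mathbb B_0$ be the subcomplex spanned
by the flats of positive rank. Then $\mathbb B$ is obtained from
$\mathbb B_0$ by attaching, for each point $c\in A$, a cone on the link
$L_c$ of $c$, which is homeomorphic to $L$.

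We use Brown's criterion \cite[Theorems~2.2 and~3.2]{Brown} in the
following form. Suppose that $H$ acts on a contractible complex with
cell stabilizers of type $\mathrm F_\infty$, and that the complex is an
increasing union of invariant cocompact subcomplexes $\mathbb B_j$.
Then $H$ is of type $\FP_n$ if and only if, for all $i<n$ and all $j$,
the map $\widetilde H_i(\mathbb B_j)\to\widetilde H_i(\mathbb B_{j'})$
vanishes for some $j'\geq j$. If $H$ is finitely generated, it is
finitely presented if and only if the corresponding condition holds for
fundamental groups.

\begin{proof}[Proof of Theorem~\ref{thm:finiteness}]
The group $H$ acts on $\mathbb B$. Every flat lies in only finitely many
flats, so the stabilizer of a simplex has finite index in the stabilizer
of its smallest flat. It is of type $\mathrm F_\infty$ by
Proposition~\ref{prop:stabilizers}.

Enumerate the $H$-orbits of points of $A$, and let $\mathbb B_j$ be the
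union of $\mathbb B_0$ with the cones over the first $j$ orbits. By
Lemma~\ref{lem:count}, each $\mathbb B_j$ is cocompact, and each omits
some point of $A$. Since $\mathbb B$ is contractible, excision gives
\begin{equation}\label{eq:homology}
 \widetilde H_i(\mathbb B_j)\cong H_{i+1}(\mathbb B,\mathbb B_j)
 \cong\bigoplus_{c\in A\setminus\mathbb B_j}\widetilde H_i(L_c).
\end{equation}
Under these isomorphisms, the inclusions
$\mathbb B_j\subset\mathbb B_{j'}$ induce the coordinate projections.
Such a projection vanishes exactly when $\widetilde H_i(L)=0$. This
proves the assertion about $\FP_n$. As $L$ is connected, $H$ is of type
$\FP_1$, and hence finitely generated.

If $L$ is simply connected, van Kampen's theorem gives
$\pi_1(\mathbb B_j)\cong\pi_1(\mathbb B)=1$, so $H$ is finitely
presented. Otherwise, given $j'$, choose $c\in A$ outside
$\mathbb B_{j'}$. The geodesic retraction of $\mathbb B\setminus\{c\}$
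onto a small sphere about $c$ restricts to a homeomorphism on $L_c$.
An essential loop in $L_c\subset\mathbb B_0$ therefore remains essential
in $\mathbb B_{j'}$. Thus
$\pi_1(\mathbb B_0)\to\pi_1(\mathbb B_{j'})$ is never trivial, and $H$
is not finitely presented.
\end{proof}

\section{Explicit families of admissible complexes}
\label{sec:examples}

We apply Theorems~\ref{thm:classification} and~\ref{thm:finiteness} to
two families. Random graphs show that admissibility is generic, while
triangulated $3$-manifolds separate finite presentability from the
homological finiteness properties.

\subsection{Generic graphs}
\label{subsec:random}

\begin{proposition}\label{prop:random}
The flag complex of a uniformly random graph on $n$ labelled vertices is
admissible with probability tending to one as $n\to\infty$.
\end{proposition}

\begin{proof}
Consider the following property: for all disjoint $P,Q\subset V$ with
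$|P|+|Q|\leq5$, some vertex outside $P\cup Q$ is adjacent to every
vertex of $P$ and to no vertex of $Q$. It fails with probability
$O(n^5(1-2^{-5})^{n-5})$. Assume that it holds. Then $L$ is connected
and every edge lies in a triangle.

Let $e$ be an edge. Any two vertices of $e^\perp$, equal or not, have a
common non-neighbour in $e^\perp$ distinct from both. Hence $e^\perp$
has at least two vertices and is not a join. Every $x\notin e$ has a
non-neighbour in $e^\perp\setminus\{x\}$, so $(e^\perp)^\perp=e$. This
proves (A1).

For a triangle $t$ and a vertex $x\notin t$, choose a vertex of
$t^\perp\setminus\{x\}$ that is not adjacent to $x$. A maximal simplex
containing this vertex and $t$ omits $x$. Thus $t$ is an intersection of
maximal simplices. Given triangles $vab$ and $vcd$, choose $x$ adjacent
to $v,a,b,c,d$, and then $y$ adjacent to $v,a,c,x$. The chain
\[
 vab,\quad vax,\quad vxy,\quad vcx,\quad vcd
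\]
completes the proof of (A2). Finally, any two vertices outside $\st v$
have a common neighbour outside $\st v$, which gives (A3).
\end{proof}

\subsection{Triangulated three-manifolds and their consequences}
\label{subsec:manifolds}

Every closed $3$-manifold has a flag triangulation with no induced cycle
of length four, by a theorem of Przytycki and \'Swi\k{a}tkowski
\cite{PS}. Such a triangulation is called \emph{flag-no-square}.

\begin{lemma}\label{lem:manifold}
A flag-no-square triangulation $L$ of a closed connected $3$-manifold
$M$ is admissible.
\end{lemma}

\begin{proof}
The link of an edge $e$ is an induced cycle of length at least five, so
$e^\perp$ is not a join. Let $x\notin e$ belong to $(e^\perp)^\perp$.
Since $x\notin e^\perp$, it is not adjacent to some $v\in e$. Together
with two nonadjacent vertices of $e^\perp$, the vertices $x$ and $v$
span an induced square. This contradiction proves (A1).

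Every triangle is the intersection of two $3$-simplices, and every
vertex link is a triangulated $2$-sphere. This gives (A2).

The closed star $D$ of a vertex $v$ is a full contractible subcomplex.
Its complement deformation retracts onto the full subcomplex on
$V\setminus\st v$. By duality,
\[
 H_0(M\setminus D;\Z/2)\cong H^3(M,D;\Z/2)\cong\Z/2,
\]
so the complement is connected. This proves (A3).
\end{proof}

\begin{theorem}\label{thm:manifold}
Let $L$ be a flag-no-square triangulation of a closed connected
$3$-manifold $M$, and let $H$ be a countable group with bounded torsion
that is measure equivalent to $B_L$. Then $H$ is finitely generated and
is not of type $\FP_4$. Moreover:
\begin{enumerate}
\item[(i)] if $H_1(M;\Z)\neq0$, then $H$ is not of type $\FP_2$;
\item[(ii)] if $H_1(M;\Z)=0$, then $H$ is of type $\FP_3$, and it is
 finitely presented if and only if $\pi_1(M)=1$.
\end{enumerate}
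Two such triangulations give measure equivalent Bestvina--Brady groups
if and only if they are isomorphic.
\end{theorem}

\begin{proof}
If $H_1(M;\Z)=0$, then $M$ is orientable, and Poincar\'e duality gives
$H_2(M;\Z)=0$ and $H_3(M;\Z)=\Z$. The statements now follow from
Lemma~\ref{lem:manifold} and
Theorems~\ref{thm:classification} and~\ref{thm:finiteness}.
\end{proof}

When $M$ is the Poincar\'e homology sphere, $B_L$ is a torsion-free
group of type $\FP_3$ whose measure equivalence class contains no
finitely presented group with bounded torsion. A triangulation of the
standard sphere has the same integral homology, yet every group with
bounded torsion in the corresponding class is finitely presented.

In both cases, the ambient group $A_L$ is finitely presented and is
measure equivalent to the graph product of copies of $\mathbb Q$ over
$L$, which is torsion-free and not finitely generated \cite{HH1}.
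The rigidity in Theorem~\ref{thm:finiteness} therefore appears only on
passing to the kernel of $\chi$, where the second identity in
\eqref{eq:web} becomes available.

\begin{thebibliography}{99}

\bibitem{Adams}
S.~Adams, \emph{Trees and amenable equivalence relations},
Ergodic Theory Dynam. Systems \textbf{10} (1990), 1--14.

\bibitem{AM}
Y.~Antol\'in and A.~Minasyan, \emph{Tits alternatives for graph
products}, J. Reine Angew. Math. \textbf{704} (2015), 55--83.

\bibitem{BFS}
U.~Bader, A.~Furman and R.~Sauer, \emph{Integrable measure equivalence
and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013),
313--379.

\bibitem{BB}
M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties
of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem{Brown}
K.~S. Brown, \emph{Finiteness properties of groups},
J. Pure Appl. Algebra \textbf{44} (1987), 45--75.

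\bibitem{BO}
N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional
approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{Davis}
M.~W. Davis, \emph{Buildings are $\mathrm{CAT}(0)$}, in Geometry and
cohomology in group theory, London Math. Soc. Lecture Note Ser. 252,
Cambridge Univ. Press, 1998, 108--123.

\bibitem{EH}
A.~Escalier and C.~Horbez, \emph{Graph products and measure equivalence:
classification, rigidity, and quantitative aspects}, arXiv:2401.04635.

\bibitem{Furman}
A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher
rank lattices}, Ann. of Math. (2) \textbf{150} (1999), 1059--1081.

\bibitem{Gromov}
M.~Gromov, \emph{Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{HH1}
C.~Horbez and J.~Huang, \emph{Measure equivalence classification of
transvection-free right-angled Artin groups},
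J. \'Ec. polytech. Math. \textbf{9} (2022), 1021--1067.

\bibitem{HH2}
C.~Horbez and J.~Huang, \emph{Integrable measure equivalence rigidity of
right-angled Artin groups via quasi-isometry}, arXiv:2309.12147.

\bibitem{Huang}
J.~Huang, \emph{Quasi-isometric classification of right-angled Artin
groups I: the finite out case}, Geom. Topol. \textbf{21} (2017),
3467--3537.

\bibitem{Kida}
Y.~Kida, \emph{Measure equivalence rigidity of the mapping class group},
Ann. of Math. (2) \textbf{171} (2010), 1851--1901.

\bibitem{KK}
S.-h. Kim and T.~Koberda, \emph{Embedability between right-angled Artin
groups}, Geom. Topol. \textbf{17} (2013), 493--530.

\bibitem{Laurence}
M.~R. Laurence, \emph{A generating set for the automorphism group of a
graph group}, J. London Math. Soc. (2) \textbf{52} (1995), 318--334.

\bibitem{MS}
C.~C. Moore and K.~Schmidt, \emph{Coboundaries and homomorphisms for
non-singular actions and a problem of H.~Helson},
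Proc. London Math. Soc. (3) \textbf{40} (1980), 443--475.

\bibitem{MSW}
L.~Mosher, M.~Sageev and K.~Whyte, \emph{Quasi-actions on trees II:
finite depth Bass--Serre trees}, Mem. Amer. Math. Soc. \textbf{214}
(2011), no.~1008.

\bibitem{OW}
D.~S. Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group
actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. (N.S.) \textbf{2}
(1980), 161--164.

\bibitem{PS}
P.~Przytycki and J.~\'Swi\k{a}tkowski, \emph{Flag-no-square
triangulations and Gromov boundaries in dimension 3},
Groups Geom. Dyn. \textbf{3} (2009), 453--468.

\bibitem{Servatius}
H.~Servatius, \emph{Automorphisms of graph groups},
J. Algebra \textbf{126} (1989), 34--60.

\bibitem{Whitney}
H.~Whitney, \emph{Congruent graphs and the connectivity of graphs},
Amer. J. Math. \textbf{54} (1932), 150--168.

\end{thebibliography}
\end{document}
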